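\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\newcommand{\tE}{\tau_{\mathrm E}}
\newcommand{\tD}{\tau_{\mathrm d}}
\newcommand{\Ne}{N_{\mathrm{eff}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E_x}
\newcommand{\J}{\mathcal J}
\newcommand{\Fc}{\mathring F}
\newcommand{\Gc}{\mathring G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Transport moments beyond the Ehrenfest time]
{Transport moments beyond the Ehrenfest time:\\
Effective random matrix theory for every Anosov map of the torus}
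\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the semiclassical limit, most channels of a chaotic cavity with fixed leads are either fully open or fully closed. Effective random matrix theory predicts that the remaining channels are counted by the classical trajectories which outlast the Ehrenfest time, and that their transmission eigenvalues follow the random matrix law. We prove this prediction for every quantized smooth area-preserving Anosov map of the two-torus. The semiclassical limit is taken first, the leads are then made small, and the law holds for most energies and most values of Planck's constant. The system contains no randomness, and no diagrammatic rules are assumed. For fixed small leads we also obtain matching upper and lower bounds on the shot noise, for all small values of Planck's constant.

The proof reduces the transport moments to words in two projections, one a function of the stable and the other of the unstable coordinate. Cancellations among these words show that the projections commute on short trajectories and are freely independent on long ones.
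\end{abstract}

\maketitle

\section{Introduction}

A cavity connected to two leads is described by a unitary scattering matrix $S$. Let $\bt$ be the block of $S$ that maps the first lead to the second, and let $T_i$ be the eigenvalues of $T=\bt^\dagger\bt$. The conductance is $\sum T_i$, the shot noise is $\sum T_i(1-T_i)$, and their ratio is the Fano factor.

For a chaotic cavity, random matrix theory (RMT) takes $S$ from a circular ensemble \cite{BS,Bee}. Suppose there are many channels, divided between the leads in proportions $p_1,p_2>0$ with $p_1+p_2=1$. The density of the $T_i$ per channel is then, with or without time reversal symmetry,
\begin{equation}\label{eq:rho}
 \rho(T)=\frac1{2\pi T}\sqrt{\frac{T-T_-}{1-T}},\qquad T_-=(p_1-p_2)^2<T<1 .
\end{equation}
For equal leads this is the bimodal law, with Fano factor $1/4$.

The semiclassical explanation of \eqref{eq:rho} sums over correlated trajectories by means of diagrammatic rules \cite{RS,MHBH,BHN}; see \cite{Nov} for a recent review. Berkolaiko and Kuipers \cite{BK} proved that these rules reproduce RMT to all orders. They also noted two things which their theorem does not reach. First, the rules have not been derived mathematically for any chaotic system. Second, the rules require the Ehrenfest time $\tE$, which grows like $\log(1/\hbar)$, to be small compared with the dwell time $\tD$. Every fixed cavity violates this condition as $\hbar\to0$.

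In that limit the noise is expected to be suppressed \cite{BvH}, by the factor $e^{-\tE/\tD}$ of Agam, Aleiner and Larkin \cite{AAL}. Silvestrov, Goorden and Beenakker \cite{SGB} proposed that short trajectories form noiseless channels, while long ones form a smaller cavity obeying RMT. This \emph{effective RMT} is supported by simulations of quantum maps \cite{TTSB,JS} and by formal trajectory sums \cite{WJ,BR,WKR}.

Rigorous results are scarce. Nonnenmacher and Zworski \cite{NZ} computed the noise of an exactly solvable Walsh model and found a fractional power of $\hbar$. Recent theorems on random matrix behaviour in quantum chaos, such as \cite{Moy,MO}, put randomness into the system. We know of no earlier proof of \eqref{eq:rho} for a deterministic chaotic system. Here we give one for the standard model of a chaotic cavity, the open quantum map \cite{FS,TTSB}.

Let $\phi=\phi_H\circ A$ be an Anosov diffeomorphism of $\mathbb T^2$. Here $A\in SL_2(\mathbb Z)$, and $\phi_H$ is the time-one map of a smooth time-dependent Hamiltonian, which need not be small. After a shift of the origin, every smooth Anosov map preserving the area form is of this type. Let $\chi$ be its Lyapunov exponent with respect to area. Let $U$ be its Weyl quantization \cite{BDB}, a unitary $N\times N$ matrix with $2\pi\hbar=1/N$.

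The leads are disjoint sets $L_1,L_2\subset\mathbb T^2$ of areas $p_1\eps$ and $p_2\eps$, so that $\tD=1/\eps$. Their union is $L$. We assume that they are \emph{admissible} (Definition~\ref{def:leads}). Discs around two generic points are always admissible. The leads are represented by mutually orthogonal projections $\Pi_1,\Pi_2$. We only require that, on coherent states $|y\rangle$,
\begin{equation}\label{eq:proj}
 \Pi_i|y\rangle=\one_{L_i}(y)|y\rangle+O(N^{-\infty})
 \quad\text{when } \operatorname{dist}(y,\partial L_i)\ge N^{-1/4}.
\end{equation}
For example, one can take the spectral projections onto $(1/2,\infty)$ and $(-\infty,-1/2)$ of the anti-Wick quantization of $\one_{L_1}-\one_{L_2}$. With $\Pi=\Pi_1+\Pi_2$ and $\Pi_0=1-\Pi$, the scattering matrix at quasi-energy $\theta$ is
\[
 S(\theta)=\sum_{k\ge1}e^{ik\theta}\,\Pi U(\Pi_0U)^{k-1}\Pi,
 \qquad \bt=\Pi_2S\Pi_1 .
\]
Finally, let $k(x)$ be the first return time of $x\in L$ to $L$. The effective number of channels is the purely classical quantity
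\begin{equation}\label{eq:Neff}
 \Ne=N\area\{x\in L:\ \|D\phi^{k(x)}(x)\|>N\}.
\end{equation}

\begin{theorem}\label{thm:main}
For every such map $\phi$, every admissible family of leads and every continuous function $\varphi$ on $[0,1]$, put $h(T)=T(1-T)\varphi(T)$. Then
\[
 \lim_{\eps\to0}\ \limsup_{N_0\to\infty}\ \frac1{N_0}\sum_{N=N_0}^{2N_0}\int_0^{2\pi}
 \bigg|\frac1{\Ne}\sum_ih(T_i)-\int h(T)\rho(T)\,dT\bigg|\frac{d\theta}{2\pi}=0 .
\]
\end{theorem}

The averages stand outside the absolute value, so the theorem describes individual scattering matrices. For most $N$ and $\theta$, the number of transmission eigenvalues in $[a,b]\subset(0,1)$ is asymptotic to $\Ne\int_a^b\rho$, and the Fano factor to $p_1p_2\,\Ne/(\eps N)$. The order of magnitude of the noise can be found for all $N$.

\begin{theorem}\label{thm:noise}
For each sufficiently small fixed $\eps$ there is $c_\eps>0$ such that, for all large $N$,
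\[
 c_\eps\Ne\le\int_0^{2\pi}\sum_iT_i(1-T_i)\,\frac{d\theta}{2\pi}\le C\Ne .
\]
Moreover $\Ne=N^{1-(1+o(1))/\chi\tD}$, where $o(1)$ tends to zero as $N\to\infty$ and then $\eps\to0$.
\end{theorem}

With $\tE=\chi^{-1}\log N$, this is the exponent predicted in \cite{AAL}. The two-sided bound is the counterpart for shot noise of the fractal Weyl law expected for resonances \cite{ST,NZ}.

It is important to state the scope of these results. They concern maps rather than billiards, and the leading order in $\Ne$. They do not cover leads that shrink so fast with $\hbar$ that $\tE\ll\tD$.

The reason a deterministic proof is possible is that a trajectory which survives until $\tE$ usually leaves soon afterwards. Seen from its midpoint, its past is a function of the stable coordinate and its future is a function of the unstable one. This picture is familiar from the fractal uncertainty principle \cite{DZ,DJN}. The main new step is to prove that these two functions become freely independent. Freeness of \emph{random} functions of position and momentum is known \cite{Far}, and averaged commutation phases of linear maps were studied in \cite{ABDF}. The mixture of commutation and freeness that we find resembles the one in \cite{Mlo}.

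Section~\ref{sec:RMT} puts the RMT prediction in the form we need. Section~\ref{sec:classical} describes classical escape, and Section~\ref{sec:semi} gives the semiclassical approximation. In Section~\ref{sec:restrict} we determine which trajectories contribute. Section~\ref{sec:sum} sums their contributions and completes the proofs.

\section{RMT prediction}\label{sec:RMT}

By polynomial approximation of $\varphi$, it suffices to prove Theorem~\ref{thm:main} for
\[
 h(T)=T^n(1-T),\qquad n\ge1,
\]
which we fix from now on. Let $F,G$ be any two projections and put $\Fc=F-p_1$, $\Gc=G-p_2$. An \emph{alternating product} is a nonempty product in which $\Fc$ and $\Gc$ alternate. The square of $\Fc$ is a combination of $\Fc$ and $1$, and likewise for $\Gc$. Hence there is a universal identity
\begin{equation}\label{eq:expand}
 h(FGF)=c_h+\sum_Yc_Y\,Y,
\end{equation}
with a finite sum over alternating products.

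The projections are \emph{free}, with traces $p_1$ and $p_2$, if all alternating products have zero normalized trace. In RMT this holds asymptotically for $\Pi_1$ and $S^\dagger\Pi_2S$. For free projections, the spectral law of $FGF$ on $(0,1)$ is \eqref{eq:rho}; see \cite{VDN,Col}. Since $h(0)=h(1)=0$, it follows that
\begin{equation}\label{eq:ch}
 c_h=\int h(T)\rho(T)\,dT .
\end{equation}
For the noise, $c_h=p_1^2p_2^2$. Our task is to find the part of the Hilbert space on which the alternating products cancel.

\section{Classical escape}\label{sec:classical}

\begin{notation}
Throughout, $N_0\le N\le2N_0$ and
\[
 \Lambda=\log N_0,\qquad \tE=\Lambda/\chi,\qquad \gamma=\eps/\chi,\qquad \ell=N_0^{-0.47}.
\]
The symbol $o(1)$ refers to the limit $N_0\to\infty$ followed by $\eps\to0$. The small parameters $\delta,\kappa,\beta$ introduced below are fixed before both limits. A quantity is \emph{negligible} if it is $O(N^{-c})$ with $c>0$ independent of $\eps$. The quantities we want are of size roughly $N^{-\gamma}$, so negligible errors do not affect them.
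\end{notation}

The stable and unstable line fields of $\phi$ are $C^1$ \cite[\S19.1]{KH}. We span them by $C^1$ vector fields $e_s,e_u$ with $e_u\wedge e_s=1$, scaled so that $D\phi$ expands $e_u$ at every point. Their flows $W^u_x(u)$ and $W^s_x(s)$ parametrize the leaves through $x$ and define length on them. Let $\sigma_j(x)$ be the logarithm of the expansion by $D\phi^j$ of $e_u$ if $j\ge0$, and of $e_s$ if $j<0$.

A \emph{standard segment} is an unstable segment of length between $1$ and $C$, carrying a probability density whose logarithm is $C$-Lipschitz. Besides bounded distortion and the closing lemma \cite{KH}, we use two known facts. Both also hold with time reversed.
\begin{itemize}
\item[(C1)] \emph{Large deviations} \cite{You}. For each $\delta>0$, all points outside a set of negligible area satisfy $|\sigma_j-\chi|j||\le\delta\Lambda$ for all $|j|\le5\tE$. We call these points \emph{typical}.
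\item[(C2)] \emph{Coupling} \cite{Dol,BL}. A point drawn from a standard segment can be coupled to a uniformly distributed point so that their images lie on one local stable leaf after a random time. This time has a uniform exponential tail.
\end{itemize}

\subsection{Leads and gates}

\begin{definition}\label{def:leads}
A family of leads is \emph{admissible} if the following hold as $\eps\to0$, with $C$ independent of $\eps$.
\begin{itemize}
\item[(L1)] For all $r>0$, the $r$-neighbourhood of $\partial L_i$ has area at most $Cr$.
\item[(L2)] A stable or unstable segment of unit length meets $L_i$ in at most $C$ intervals, of total length at most $C\sqrt\eps$.
\item[(L3)] $\sum_{1\le j\le\log^2\eps}\area(L\cap\phi^{-j}L)=o(\eps)$.
\end{itemize}
\end{definition}

\begin{example}
Take discs centred at distinct points $z_1,z_2$ such that $\phi^jz_i\notin\{z_1,z_2\}$ for all $j\ge1$. Condition (L1) is clear, and (L2) holds because the leaves have bounded curvature. Each fixed term of (L3) vanishes for small $\eps$. Following unstable segments of length $\sqrt\eps$ and using (L2), we see that the $j$th term is at most $C\eps(e^{-cj}+\sqrt\eps)$. So (L3) holds.

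For a small perturbation of a linear map, the usual vertical strips are admissible too. Each term of (L3) is then $O(\eps^2)$.
\end{example}

\begin{definition}
Fix $x$. A \emph{gate} is a component of the set $\{u:\phi^jW^u_x(u)\in L_i\}$, where $j\ge0$. Its \emph{label} is $i$, and its \emph{scale} is the value of $\sigma_j$ at its midpoint. The \emph{exit scale} $\sigma^+(u)$ and the \emph{exit label} of $u$ are those of the earliest gate containing $u$. The \emph{entry scale} $\sigma^-(s)$ and the \emph{entry label} are defined in the same way on $W^s_x$, using $j\le-1$.
\end{definition}

By (L2) and bounded distortion, $\sigma_j$ varies by $O(\sqrt\eps)$ on a gate. So of two overlapping gates, the earlier one has the smaller scale. We state the next two lemmas for exits; they hold equally for entries.

\begin{lemma}\label{lem:gates}
Let $\Delta$ be an interval of length $e^{-\alpha}$, with $\alpha\ge0$. The following hold uniformly in $x$, $\alpha$ and $\Delta$.
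\begin{enumerate}
\item For $r\ge1$, $\Delta$ meets at most $Cr$ gates with scale in $(\alpha-r,\alpha]$.
\item Choose $u$ uniformly in $\Delta$, and let $\alpha+y/\gamma$ be the scale of the first gate containing $u$ whose scale exceeds $\alpha$. As $\eps\to0$, the variable $y$ becomes exponential with mean one. The label becomes independent of $y$, with law $(p_1,p_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The gates in (1) arise at $O(r)$ times, at each of which the image of $\Delta$ has bounded length. Now apply (L2).

Part (2) is a hitting time law of the usual kind \cite{Hir}. Put $j_0=\log^2\eps$, and call the record of visits to $L_1$ and $L_2$ the \emph{itinerary}. By (C2) and (L1), a point of a standard segment has, after time $j_0/2$, the same itinerary as a uniformly distributed point, with probability $1-o(1)$.

The same is true after time $j_0$ for a uniformly chosen point of $L_i$. Indeed, by (L2), all but a fraction $O(\eps)$ of $L_i$ consists of unstable segments longer than $\eps^2$. These become unions of standard segments within $j_0/2$ steps. By (L3), such a point returns to $L$ before time $j_0$ with probability $o(1)$.

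Let $V(k)$ be the area of the set of points that avoid $L$ at $k$ consecutive times. Apply the preceding paragraph to $\phi^{-1}$. It shows that the points whose first visit occurs at time $k$, and is to $L_i$, have area $p_i\eps(V(k)+o(1))$, uniformly in $k$. The sum over $i$ equals $V(k)-V(k+1)$. Thus $V(y/\eps)\to e^{-y}$, and the label is asymptotically independent of the time.

Now iterate $\Delta$ until its image is a standard segment, which happens at scale $\alpha+O(1)$. By (L2), a visit within the $O(1)$ preceding or the $j_0$ following steps has probability $O(j_0\sqrt\eps)$. After that the coupling applies. The ergodic theorem converts a time $y/\eps$ into a gain in scale of $(y+o(1))/\gamma$.
\end{proof}

\subsection{The surviving set}

Let $B(\alpha)=\{|u|\le\ell/2:\sigma^+(u)>\alpha\}$, and let $m(\alpha)$ be its length. Put $\bar m(\alpha)=m(\alpha)+\ell N_0^{-c_1}$, where $c_1>0$ is a small constant depending only on $\phi$ and the constant in (L2). Write $D=-i\partial_u$. In the next lemma all functions are set to zero for $|u|>\ell/2$.

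\begin{lemma}\label{lem:survive}
The following hold uniformly in $x$ and in $\alpha\ge0.49\Lambda$.
\begin{enumerate}
\item $\bar m(\alpha)\le e^{1/4}\bar m(\alpha+1)$.
\item For fixed $y>0$, the function
\[
 g=\one[\text{label }i,\ \alpha<\sigma^+\le\alpha+y/\gamma]-p_i(1-e^{-y})\one_{B(\alpha)}
\]
satisfies $|\int g|+\int|(1-e^{-\alpha}|D|)_+\,g|^2=o(\bar m(\alpha))$.
\item If $g$ is $\one_{B(\alpha)}$ or $\one[\text{label }i,\ \sigma^+\le\alpha]$, then $\int||D|^{1/4}g|^2\le Ce^{\alpha/2}\bar m(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a growth lemma of the kind used for billiards \cite{CM}. Let $e^\alpha q(\alpha)$ be the number of components of $B(\alpha)$, and put $M=m+q$. Then $B(\alpha)$ is covered by at most $e^\alpha M(\alpha)$ intervals of length $e^{-\alpha}$. Lemma~\ref{lem:gates} gives, for fixed $r\ge1$,
\[
 q(\alpha+r)\le Cre^{-r}q(\alpha)+Cr\,m(\alpha),\qquad
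 m(\alpha+r)\ge m(\alpha)-o(1)M(\alpha).
\]
Choose $r$ so that $Cre^{-r}\le1/4$. The inequality $q\le4Cr\,m$ is then preserved by a step of size $r$. If it fails, the step halves $q$. We start near $\alpha=0.47\Lambda$, where $M\le C\Lambda\ell$ by Lemma~\ref{lem:gates}(1). It follows that
\begin{equation}\label{eq:growth}
 M(\alpha)\le C\bar m(\alpha)\qquad(\alpha\ge0.48\Lambda).
\end{equation}
This gives (1), in fact for all $\alpha\ge0.48\Lambda$.

For (2), cut the line into cells of length $e^{-\alpha}/R$, with $R$ large and fixed. The cells containing an endpoint of $B(\alpha)$ have total length at most $2M/R$. The gates with scale in $(\alpha,\alpha+\log R]$ cover a part of $B(\alpha)$ of length $o(M)$. Apart from these gates, $g$ has mean $o(1)$ on each cell inside $B(\alpha)$, by Lemma~\ref{lem:gates}(2). So the function $\bar g$ of cell averages is bounded and has $L^1$ norm at most $(C/R+o(1))M$. By the Poincar\'e inequality on each cell and duality, the part of $g-\bar g$ with frequencies below $e^\alpha$ has $L^2$ norm at most $C\sqrt M/R$. Now use \eqref{eq:growth} and let $R\to\infty$.

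For (3), suppose $g$ is bounded by one and is constant on each of a family of intervals $\Delta$ covering its support. Then $\int|g(u+w)-g(u)|^2du\le C\sum\min(|\Delta|,|w|)$. Integrating against $|w|^{-3/2}dw$ gives $\int||D|^{1/4}g|^2\le C\sum|\Delta|^{1/2}$.

Between scales $\alpha'$ and $\alpha'+1$, the gates remove at most $Ce^{\alpha'}M(\alpha')$ intervals, of total length at most $M(\alpha')$. By Cauchy--Schwarz they contribute at most $Ce^{\alpha'/2}M(\alpha')$. The components of $B(\alpha)$ obey the same bound with $\alpha'=\alpha$. The scales above $0.48\Lambda$ give a geometric series, by \eqref{eq:growth} and (1). The lower scales together give at most $C\Lambda\ell e^{0.24\Lambda}$, which is below $e^{\alpha/2}\ell N_0^{-c_1}$.
\end{proof}

\begin{lemma}\label{lem:V}
For fixed $0<y\le4$, $V(y\tE)=N^{-\gamma(y+o(1))}$. Also $\Ne=N^{1-\gamma(1+o(1))}$.
\end{lemma}

\begin{proof}
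Run the preceding proof on a segment of unit length. There $q\le Cm$ holds from the start, so $m(\alpha+1/\gamma)=(e^{-1}+o(1))m(\alpha)$ for all $\alpha\ge0$. Iterate this, average over segments, and use (C1) to pass from scales to times. This gives the first claim.

By (C1), up to negligible errors, $\Ne/N$ lies between the areas of the sets $\{x\in L:k(x)>k\}$ for $k=(1\pm\delta)\tE$. Such an area equals $V(k)-V(k+1)$ and decreases with $k$. It therefore lies between $(V(k)-V(2k))/k$ and $V(k)$.
\end{proof}

\section{Semiclassical approximation}\label{sec:semi}

Write $\tr=N^{-1}\Tr$, $\|X\|^2=\tr X^\dagger X$ and $\Pi_i(j)=U^{-j}\Pi_iU^j$. Let $L_0$ be the complement of $L$. For a state $\psi$ on the line, $[\psi]_x$ denotes its translate to the phase space point $x$, periodized to the torus. Coherent states satisfy $N\int|y\rangle\langle y|\,dy=1$. We use two standard properties of $U$, and of $U^{-1}$ \cite{BDB,CR}.
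\begin{itemize}
\item[(Q1)] $|\langle y'|U|y\rangle|\le C_k(1+\sqrt N\operatorname{dist}(y',\phi y))^{-k}$ for every $k$.
\item[(Q2)] Let $\psi$ be a Gaussian state whose centre and widths are at most $R\le N^{-0.4}$. Up to a phase and an error $O(NR^3)$, the vector $U[\psi]_x$ equals $[\psi']_{\phi x}$, where $\psi'$ is the metaplectic image of $\psi$ under $D\phi(x)$.
\end{itemize}
The error in (Q2) comes from the cubic Taylor remainder of the Hamiltonian in Duhamel's formula.

\subsection{Commutation before the Ehrenfest time}

A vector is \emph{concentrated} within $R$ of $y$ if its overlaps with all coherent states farther from $y$ are $O(N^{-\infty})$. Let $y$ be typical with tolerance $\delta$, and let $\psi$ be concentrated within $R\ge N^{-1/2}$ of $\phi^iy$, where $0\le i\le\tE$.

By (Q1), $U^j\psi$ is concentrated on the endpoints of pseudo-orbits with jumps at most $N^{-1/2+\delta}$. Their deviations from the orbit of $y$ satisfy
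\[
 d_{j+1}=D\phi\,d_j+O(|d_j|^2+N^{-1/2+\delta}).
\]
A product of $j$ consecutive derivatives along this orbit has norm at most $CN^{2\delta}e^{\chi j}$. Hence, by induction,
\begin{equation}\label{eq:track}
 U^j\psi\text{ is concentrated within }RN^{4\delta}e^{\chi j}\text{ of }\phi^{i+j}y,
\end{equation}
as long as this radius is below $N^{-3\delta}$.

\begin{lemma}\label{lem:commute}
Fix $\kappa>0$. If $|j-j'|\le(1-\kappa)\tE$, then $\|[\Pi_i(j),\Pi_{i'}(j')]\|$ is negligible.
\end{lemma}

\begin{proof}
After conjugating by a power of $U$, both times are at most $(1-\kappa)\tE/2+1$ in modulus. Take $\delta=\kappa/20$. For typical $y$, \eqref{eq:track} and its time reversal place $U^j|y\rangle$ within $CN^{-\kappa/4}$ of $\phi^jy$. By (L1) and \eqref{eq:proj}, for all $y$ outside a negligible set,
\[
 \Pi_i(j)|y\rangle=\one_{L_i}(\phi^jy)|y\rangle+O(N^{-\infty}).
\]
The same holds for $\Pi_{i'}(j')$. Now integrate over $y$.
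\end{proof}

\subsection{A local model across the Ehrenfest time}

Put $j_{\max}=\lfloor0.51\tE\rfloor$. Given $x$, use the coordinates $w=ue_u(x)+se_s(x)$ on the plane. Their quantizations on $L^2(\mathbb R)$ satisfy $[\hat u,\hat s]=i\hbar$. The \emph{box} is the set $|u|,|s|\le\ell/2$. We write $\tr_x=(N\ell^2)^{-1}\Tr$, and $\Ex$ for the average over $x\in\mathbb T^2$.

To $\Pi_i(j)$, for $i=0,1,2$, we associate the \emph{local projection}
\[
 \pi_{i,j}=
 \begin{cases}
 \one[\,|\hat u|\le\ell/2,\ \phi^jW^u_x(\hat u)\in L_i\,],&0\le j\le j_{\max},\\
 \one[\,|\hat s|\le\ell/2,\ \phi^jW^s_x(\hat s)\in L_i\,],&-j_{\max}\le j<0 .
 \end{cases}
\]

\begin{lemma}\label{lem:local}
Let $Y_1,Y_2$ be products of $O(\Lambda)$ operators $\Pi_i(j)$ with $|j|\le j_{\max}$. Suppose each contains a factor with $j\ge0$ and a factor with $j<0$. Let $y_1,y_2$ be the corresponding products of local projections. There is $c_0=c_0(\phi)>0$ such that, for $|d|\le c_0\Lambda$,
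\[
 \tr(Y_1^\dagger U^dY_2)=\delta_{d,0}\,\Ex\tr_x(y_1^\dagger y_2)+\text{negligible}.
\]
Furthermore, choose $x$ uniformly, and $w$ uniformly in the box. Then $x+w$ is uniformly distributed up to a negligible error. Except with negligible probability, for $|j|\le j_{\max}$ it has the future itinerary of $W^u_x(u)$ and the past itinerary of $W^s_x(s)$, with the same $\sigma_j$ up to $O(1)$.
\end{lemma}

\begin{proof}
The point $x+w$ is uniform up to a factor $1+O(\ell)$ because $e_u$ and $e_s$ are $C^1$. Let $\varphi_w$ be the coherent states on the line, and define the contraction
\[
 \J=N\int_{\rm box}|[\varphi_w]_x\rangle\langle\varphi_w|\,dw .
\]
Write $X\simeq X'$ if $\Ex\tr_x|X-X'|^2$ is negligible. The main claim is
\begin{equation}\label{eq:intertwine}
 \Pi_i(j)\,\J\simeq\J\,\pi_{i,j}.
\end{equation}
By symmetry we may take $j\ge0$.

Let $\psi_w$ be the Gaussian state centred at $w$ with widths of order $N^{-0.52}$ in $u$ and $N^{-0.48}$ in $s$. These states also resolve the identity. Discard a layer of thickness $N^{-0.475}$ around the boundary of the box; its relative area is negligible. For the remaining $w$ outside the box, $\J\psi_w$ is $O(N^{-\infty})$ and decays rapidly in $w$. For those inside, $\J\psi_w=[\psi_w]_x+O(N^{-\infty})$.

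Take $\delta=10^{-4}$. We may assume that $x$ and $y=W^u_x(u)$ are typical. Up to time $j_1=\lfloor0.03\tE\rfloor$, the linearly evolved packet stays within $N^{-0.43}$ of the orbit of $x$. So (Q2) applies, with negligible total error. At time $j_1$ the stable offset of the packet has shrunk to $O(N^{-1/2+\delta})$, and its larger width is $O(N^{-0.49+\delta})$. The nonlinear correction to its centre is $O(N^{-0.86})$. Thus the packet is concentrated within $N^{-0.49+2\delta}$ of $\phi^{j_1}y$. By \eqref{eq:track}, it stays within $N^{-0.005}$ of $\phi^jy$ until time $j_{\max}$. The same estimates apply to the classical orbit of $x+w$, which with (L1) proves the last assertion of the lemma.

Outside a negligible set of $(x,u)$, the point $\phi^jy$ is at least $2N^{-0.005}$ away from $\partial L_i$. Then $(\Pi_i(j)-\pi_{i,j}(u))\J\psi_w$ is negligible, by \eqref{eq:proj}. Bessel's inequality now gives \eqref{eq:intertwine} with $\pi_{i,j}$ replaced by $N\int\pi_{i,j}(u)|\psi_w\rangle\langle\psi_w|\,dw$. This operator is $\pi_{i,j}$ smoothed on the length $N^{-0.52}$. The smoothing can be removed, since $\pi_{i,j}$ is constant within $N^{-0.52+\delta}$ of all but a negligible fraction of points. This proves \eqref{eq:intertwine}.

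Let $\Theta=\one[|\hat u|\le\ell/2]\,\one[|\hat s|\le\ell/2]$. The operators $\Theta$, $\Theta^\dagger$ and $\J^\dagger\J$ have $\tr_x$-norm at most one, up to a negligible error, and almost fix the coherent states well inside the box. Hence $\J^\dagger\J\simeq\Theta\simeq\Theta^\dagger$. By \eqref{eq:intertwine} and its adjoint, $\J^\dagger\J$ commutes with every local projection in the sense of $\simeq$. The product $y_2$ contains adjacent functions of $\hat u$ and $\hat s$, and between them it absorbs $\Theta$ or $\Theta^\dagger$. Therefore $\J^\dagger\J y_2\simeq y_2$.

For any contraction $Y$, expanding in coherent states gives $\tr Y=\Ex\tr_x(\J^\dagger Y\J)$ up to a negligible error. Together with \eqref{eq:intertwine}, this proves the case $d=0$.

For $d\ne0$ and $c_0$ small, (Q1) gives $\J^\dagger U^d\J=O(N^{-\infty})$ unless $x$ and $\phi^dx$ are within $N^{-0.4}$. By the closing lemma, such an $x$ is within $CN^{-0.4}$ of one of at most $C^{|d|}$ periodic points. These $x$ form a negligible set.
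\end{proof}

\section{Restrictions on trajectory lengths}\label{sec:restrict}

We now express the moments through two local projections.
\begin{itemize}
\item $G(u)$ is the indicator that the first visit of $W^u_x(u)$ to $L$ at a time $j\ge0$ is to $L_2$, and occurs by time $j_{\max}$.
\item $F(s)$ is the indicator that the last visit of $W^s_x(s)$ to $L$ before time $0$ is to $L_1$, and occurs at a time $-j^-(s)\ge-j_{\max}$.
\end{itemize}
Both vanish outside $[-\ell/2,\ell/2]$. We write $G=G(\hat u)$ and $F=F(\hat s)$.

Fix $\kappa>0$, small in terms of $n$ and $\phi$, and put $\mathcal E=N^{-\kappa\gamma/2}\Ne/N$.

\begin{lemma}\label{lem:restrict}
For small $\eps$ and every integer $j$ with $|j-\tE/2|\le\tE/400$,
\[
 \int_0^{2\pi}\Big|\tr h(T(\theta))-\Ex\tr_x\big(\one[j^-=j]\,h(FGF)\big)\Big|\frac{d\theta}{2\pi}=O(\mathcal E).
\]
\end{lemma}

\begin{proof}
Write $\bt=\sum e^{ik\theta}\bt_k$, where
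\[
 \bt_k=U^k\,\Pi_2(k)\Pi_0(k-1)\cdots\Pi_0(1)\Pi_1(0).
\]
Call $k$ \emph{short} if $k\le k_-=(1-\kappa)\tE$, \emph{long} if $k>k_+=(1+3\kappa)\tE$, and \emph{critical} otherwise. Split $\bt=\bt_{\rm sh}+\bt_{\rm cr}+\bt_{\rm lg}$ accordingly. Since $S$ is unitary, each part has operator norm $O(\Lambda)$. Unitarity of $U$ gives, for any $X$,
\begin{equation}\label{eq:tail}
 \sum_{k'>k}\|\bt_{k'}X\|^2\le\|(\Pi_0U)^k\Pi_1X\|^2 .
\end{equation}

If $k$ is short, the projections in $\bt_k$ commute up to negligible errors, by Lemma~\ref{lem:commute}. Hence $\bt_k\bt_k^\dagger\bt_k-\bt_k$ is negligible. So is $(\Pi_0U)^k\Pi_1\bt_k^\dagger$, which contains both $\Pi_0(k)$ and $\Pi_2(k)$. By \eqref{eq:tail} and its time reversal,
\begin{equation}\label{eq:orth}
 \sum_{k'\ne k}\big(\|\bt_{k'}\bt_k^\dagger\|^2+\|\bt_k^\dagger\bt_{k'}\|^2\big)\text{ is negligible for short }k .
\end{equation}
Thus $\bt_{\rm sh}$ is almost a partial isometry, orthogonal on both sides to the rest of $\bt$. It contributes equally to $\tr T^n$ and $\tr T^{n+1}$, and so drops out of $\tr h(T)$.

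Next, for $k\le k_++1$, Lemma~\ref{lem:local} bounds $\|(\Pi_0U)^k\Pi_1\|^2$ by $V(k)$ plus a negligible error. By \eqref{eq:tail} and Cauchy--Schwarz, the terms containing $\bt_{\rm lg}$ are bounded in $L^1(d\theta)$ by
\[
 \Lambda^C\sqrt{V(k_-)V(k_+)}+\text{negligible}=N^{-\gamma(1+\kappa+o(1))}.
\]
This is $O(\mathcal E)$, by Lemma~\ref{lem:V}. So we may replace $\bt$ by $\bt_{\rm cr}$.

It remains to consider the terms
\begin{equation}\label{eq:term}
 \tr\big(\bt_{k_{2n}}^\dagger\bt_{k_{2n-1}}\cdots\bt_{k_2}^\dagger\bt_{k_1}\big),
\end{equation}
and the same terms with $n+1$ in place of $n$. We cut each trajectory in two. Put
\[
 \mathcal A_j=\Pi_0(-1)\cdots\Pi_0(1-j)\Pi_1(-j),\qquad
 \mathcal B_{j}=\Pi_2(j)\Pi_0(j-1)\cdots\Pi_0(0).
\]
Then $\bt_{j+j'}=U^{j'}\mathcal B_{j'}\mathcal A_jU^j$. Starting from $j^-_1=j$, define the cuts by
\[
 k_{2i-1}=j_i^-+j_i^+,\qquad k_{2i}=j_{i+1}^-+j_i^+ .
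\]
All powers of $U$ in \eqref{eq:term} then cancel, except for one factor $U^d$ with $d=j_1^--j_{n+1}^-$.

If all the $k_i$ are critical, then every $j_i^\pm$ lies in $[1,j_{\max}]$ and $|d|\le c_0\Lambda$, because $\kappa$ is small. By Lemma~\ref{lem:local}, the terms with $d\ne0$ are negligible. The terms with $d=0$ do not depend on $\theta$.

Finally, we add all the other terms with $d=0$, $1\le j_i^-\le j_{\max}$ and $0\le j_i^+\le j_{\max}$. By \eqref{eq:orth}, a term containing a short $k_i$ is negligible unless all the $k_i$ are equal. Those terms cancel between $n$ and $n+1$. The terms with a long $k_i$ and no short one sum to $O(\mathcal E)$ as before. The local versions of $\mathcal A_j$ and $\mathcal B_j$ are projections which sum to $F$ and $G$. So by Lemma~\ref{lem:local} the completed sum is $\Ex\tr_x(\one[j^-=j]\,h(FGF))$, up to a negligible error.
\end{proof}

We now pass from entry times to entry scales. Fix a small $\beta>0$. Let $I$ be an interval centred at $\Lambda/2$, of length $\Lambda/250+O(\beta/\gamma)$, divided into \emph{blocks} $(\alpha^-,\alpha^-+\beta/\gamma]$. For each block put $\alpha^+=\Lambda-\alpha^-$. Let $m^+,\bar m^+$ be the lengths of Lemma~\ref{lem:survive} for exits at scale $\alpha^+$. Let $m^-,\bar m^-$ be those for entries at scale $\alpha^-$. Angle brackets denote the average over $\theta$.

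\begin{lemma}\label{lem:blocks}
We have
\begin{align}
 \frac\chi{|I|}\,\Ex\tr_x\big(\one[\sigma^-\in I]\,h(FGF)\big)&=(1+o(1))\langle\tr h(T)\rangle+O(\mathcal E),\label{eq:quantum}\\
 \frac\chi{|I|}\sum_{\rm blocks}\Ex\frac{\beta\,m^+m^-}{\ell^2}&=(1+O(\beta)+o(1))\frac{\Ne}N .\label{eq:class}
\end{align}
\end{lemma}

\begin{proof}
The map $E\mapsto\tr_x(\one_E(\hat s)h(FGF))$ is a positive measure on the box, bounded by $|E|/\ell$. By (C1), up to negligible sets, $\{\sigma^-\in I\}$ lies between two sets on which $j^-$ ranges over intervals of lengths $(1\pm\delta)|I|/\chi$. Summing Lemma~\ref{lem:restrict} over $j$ gives \eqref{eq:quantum}.

For \eqref{eq:class}, consider the points of the torus that last visited $L$ exactly $j$ steps ago, and whose expansion between that visit and the next exceeds $N$. By invariance of area and (C1), their area is $\Ne/N$ up to a negligible error, for every $j$ as in Lemma~\ref{lem:restrict}. We sum over $j$ as before and use the last assertion of Lemma~\ref{lem:local}. This shows that $|I|\Ne/(\chi N)$ is, up to a factor $1+o(1)$, the probability that
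\[
 \sigma^-(s)\in I,\qquad \sigma^+(u)+\sigma^-(s)>\Lambda+O(1).
\]
Given $x$, the variables $u$ and $s$ are independent. By Lemma~\ref{lem:survive}, each block contributes $\ell^{-2}[(\beta+O(\beta^2))m^+m^-+o(\bar m^+\bar m^-)]$. The difference between $\bar m^\pm/\ell$ and $m^\pm/\ell$ is negligible.
\end{proof}

Two adjustments will be convenient; each changes these formulae negligibly. First, where $\sigma^\pm\le0.505\Lambda$, we drop the time restriction from the definitions of $F$ and $G$. By (C1) this affects only atypical points. Second, we let $N$ be a real number in the local model. Changing $N$ by at most one is equivalent to dilating $u$ by a factor $1+O(1/N)$, and this changes $G$ on a negligible fraction of the box. The sum over $N$ thus becomes an integral.

\section{Summation over the words}\label{sec:sum}

In this section we evaluate the contribution of a single $x$ and a single block. All estimates are uniform in both.

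\subsection{Letters and words}

Rescale $u$ by $e^{\alpha^+}$ and $s$ by $e^{\alpha^-}$. Then
\[
 [\hat u,\hat s]=i\eta,\qquad \eta=\frac{N_0}{2\pi N}\in\Big[\frac1{4\pi},\frac1{2\pi}\Big].
\]
The functions $F$ and $G$ do not depend on $\eta$. The \emph{depth} of $u$ is $\gamma(\sigma^+(u)-\alpha^+)$, and the depth of $s$ is $\gamma(\sigma^-(s)-\alpha^-)$. Outside the box the depth is $-\infty$. We write $\one_{(a,a']}$, $\one_{>a}$ and $\one_{\le a}$ for indicators of ranges of depth.

We normalize the measures $du$ and $ds$ so that the original lengths $\bar m^+$ and $\bar m^-$ have measure one. Put $\omega^\pm=m^\pm/\bar m^\pm$. Let $E_a=(1-e^{-a/\gamma}|D|)_+$, which is convolution with a Fej\'er kernel of width $e^{-a/\gamma}$. Lemmas~\ref{lem:gates} and \ref{lem:survive} give the following, for fixed $a<a'$.
\begin{itemize}
\item[(A1)] $\|\one_{>a}\|^2=\omega^+e^{-a}+o(1)$.
\item[(A2)] For $g=\one_{>a}$ or $g=G\one_{\le a}$, we have $\||D|^{1/4}g\|^2\le C_ae^{a/2\gamma}$.
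\item[(A3)] For $g=\Gc\one_{(a,a']}$, both $\|E_ag\|$ and $\int g$ are $o(1)$.
\item[(A4)] On every interval of length at least $e^{-a/\gamma}$, the mean of $\one_{(a,a']}$ is at most $2(a'-a)+o(1)$.
\end{itemize}
The same hold for functions of $s$, with $F$, $\omega^-$ and the smoothing $E'_b$. No other information about the dynamics is used below.

For operators, let $\langle X,Y\rangle_\eta$ be the multiple of $\Tr X^\dagger Y$ for which $\|f(\hat s)g(\hat u)\|_\eta=\|f\|\|g\|$. Thus
\[
 \tr_xX^\dagger Y=\ell^{-2}\bar m^+\bar m^-\langle X,Y\rangle_\eta .
\]
From now on $\|X\|^2$ and $\langle X,Y\rangle$ denote averages over $\eta$, and $X\approx Y$ means $\|X-Y\|=o(1)$.

The operation $E_a$ acts on operators by averaging translations in $u$ against the Fej\'er kernel, and $E'_b$ does the same in $s$. Both are self-adjoint contractions, and $\|E_aX\|$ increases with $a$.

A function of $u$ is \emph{resolved at depth $a$} if it is a fixed linear combination of $1$, $\one_{>a'}$ and $G\one_{\le a'}$ with $a'\le a$. The same term is used for functions of $s$.

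\begin{lemma}\label{lem:basic}
Let $g(u)$ be resolved at depth $a$, and let $f(s)$ be resolved at depth $b$.
\begin{enumerate}
\item $\|g(\cdot+w)-g\|=o(1)$ for $w=O(e^{-a/\gamma})$, and $E_ag\approx g$.
\item If $a+b<0$, then $\|[f,g]\|_\eta=o(1)$ uniformly in $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1), $g$ is within $O(\sqrt\delta)+o(1)$ of a function resolved at depth $a-\delta$. For that function, (1) follows from (A2) and $|e^{iw\xi}-1|^2\le C|w\xi|^{1/2}$. For (2), subtract constants, and let $\nu_g,\nu_f$ be the normalized measures $|\hat g|^2d\xi$, $|\hat f|^2d\lambda$. Then
\[
 \|[f,g]\|_\eta^2=4\iint\sin^2(\eta\xi\lambda/2)\,d\nu_g(\xi)\,d\nu_f(\lambda),
\]
which is $O(e^{(a+b)/2\gamma})$ by (A2).
\end{proof}

\begin{definition}
A \emph{$u$-letter} with range $(a,a']$ is either $\Gc\one_{(a,a']}$, called \emph{centred}, or $\one_{(a,a']}$, called \emph{plain}. We define $s$-letters likewise, using $\Fc$. A \emph{word} is a product of at least two letters of alternating types, such that the lower endpoints $a,b$ of any two adjacent letters satisfy $a+b>0$.

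A \emph{$u$-word} is a word in which all letters are centred, except that the rightmost may be a plain $s$-letter. An \emph{$s$-word} is defined symmetrically.
\end{definition}

Every letter is bounded by one and has a neighbour of the other type. So replacing a letter by another bounded function changes a word by at most a constant times the $L^2$ distance between the two functions.

\begin{example}
For centred letters $f,g$ with $a+b>0$,
\[
 \langle gf,fg\rangle_\eta=\iint\cos(\eta\xi\lambda)\,d\nu_g(\xi)\,d\nu_f(\lambda).
\]
By (A3), almost all the mass has $|\xi\lambda|\ge e^{(a+b)/\gamma}/4$. So the average over $\eta$ vanishes in the limit. This is the first of the identities that make up freeness. The next lemma supplies all the others.
\end{example}

\subsection{Cancellations among the words}

For a $u$-word $Z$, let $Z^{\le a}$ be obtained by multiplying every $u$-letter by $\one_{\le a}$. For an $s$-word, $Z^{\le b}$ truncates the $s$-letters instead. The key fact is that smoothing acts letter by letter.

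\begin{lemma}\label{lem:smooth}
For every $u$-word $Z$ and every $a$, we have $E_aZ\approx Z^{\le a}$. Likewise $E'_bZ\approx Z^{\le b}$ for every $s$-word.
\end{lemma}

\begin{proof}
We prove both statements together, by induction on the number $k$ of letters in the smoothed variable. The proof has two parts. The first shows that a word rarely returns to the same narrow range of depths. The second shows that all terms without such a return cancel.

\emph{Part 1.} Assume the lemma for $s$-words with at most $k$ $s$-letters. Let
\[
 Z=f_1g_1f_2\cdots g_{k-1}f_kP
\]
be an $s$-word, where $P=\one_{(a,a+\beta']}(\hat u)$ and all the $g_i$ are supported at depths at most $a$. We claim that
\begin{equation}\label{eq:pinch}
 \|PZ\|^2\le2\beta'\|Z\|^2+o(1).
\end{equation}

At a cost $O(\sqrt\delta)$, we may truncate the $g_i$ at depth $a-2\delta$. Let $b_0$ be the lower endpoint of $f_k$, so that $a+b_0>0$ and $Z^{\le b_0}=0$. With $b_j=b_0+j\delta$, we have a finite decomposition
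\[
 Z=\sum_jZ_j,\qquad Z_j=Z^{\le b_{j+1}}-Z^{\le b_j}.
\]

Write each operator in the form $\int e^{i\lambda\hat s}z(\lambda,\hat u)\,d\lambda$. Its norm is a fixed multiple of the $L^2$ norm of its symbol $z$. The operation $E'_b$ multiplies $z$ by $(1-e^{-b/\gamma}|\lambda|)_+$. Left multiplication by $P$ multiplies $z$ by $P(u-\eta\lambda)$.

By hypothesis, $E'_{b_j}Z_j\approx0$ and $E'_{b_{j+1}}Z_j\approx Z_j$. So the symbol $z_j$ of $Z_j$ is supported, up to $o(1)$, in the band
\begin{equation}\label{eq:band}
 \tfrac12e^{b_j/\gamma}<|\lambda|\le\tfrac12e^{b_{j+1}/\gamma}.
\end{equation}
These bands are disjoint, and multiplication by $P$ preserves them. It therefore suffices to prove \eqref{eq:pinch} for each $Z_j$.

We next show that $z_j$ hardly depends on $\eta$ over intervals of length
\[
 \vartheta=2e^{-(a+b_j)/\gamma}=o(1).
\]
In both words making up $Z_j$, replace each truncated $s$-letter by its image under $E'_{b_{j+1}}$, and each $g_i$ by $E_{a-2\delta}g_i$. This costs $o(1)$, by Lemma~\ref{lem:basic}. The letters remain bounded by one. By Bernstein's inequality, the $s$-letters now have Lipschitz constant at most $e^{b_{j+1}/\gamma}$. The $g_i$ now have frequencies at most $e^{(a-2\delta)/\gamma}$.

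Apply the adjoint of such a word to a plane wave. We find that the Fourier transform in $\lambda$ of its symbol is, up to complex conjugation, the function
\[
 (s,u)\longmapsto f_1(s)\,\big[P\,f_k(s+\eta D)\,g_{k-1}\cdots g_2\,f_2(s+\eta D)\,g_1\big](u).
\]
For $k=1$ this is $f_1(s)P(u)$. Each multiplier $f_i(s+\eta D)$ acts on a function with frequencies at most $ke^{(a-2\delta)/\gamma}$. Changing $\eta$ by $O(\vartheta)$ changes the multiplier on those frequencies by at most
\[
 C\vartheta\,e^{b_{j+1}/\gamma}e^{(a-2\delta)/\gamma}=2Ce^{-\delta/\gamma}.
\]
Hence the symbol changes by $o(1)$ in $L^2$.

Divide the range of $\eta$ into intervals of length between $\vartheta$ and $2\vartheta$, and freeze $z_j$ on each. If $\lambda$ lies in \eqref{eq:band}, then as $\eta$ crosses one interval, $u-\eta\lambda$ sweeps a length of at least $e^{-a/\gamma}$. By (A4), the mean of $P(u-\eta\lambda)$ over that interval is at most $2\beta'+o(1)$. This proves \eqref{eq:pinch} for $Z_j$. Letting $\delta\to0$ proves it for $Z$.

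\emph{Part 2.} Let $Z$ be a $u$-word with $k$ $u$-letters, and assume the lemma for fewer than $k$ letters. Lemma~\ref{lem:basic}(1) gives $E_aZ^{\le a}\approx Z^{\le a}$. We must show that $X=E_a(Z-Z^{\le a})$ is $o(1)$.

Choose a finite grid $a=a_0<a_1<\cdots$ with steps $\beta_i=a_{i+1}-a_i\le\delta$. We require it to contain all endpoints of $u$-letters that lie above $a$. Then
\[
 Z-Z^{\le a}=\sum_i\big(Z^{\le a_{i+1}}-Z^{\le a_i}\big).
\]
Expand the $i$th difference into fewer than $2^k$ words. In each of them, at least one $u$-letter has the top range $(a_i,a_{i+1}]$, and the other $u$-letters are supported at depths at most $a_i$.

Suppose exactly one letter $g$ has the top range. By Lemma~\ref{lem:basic}(1), the other $u$-letters are almost invariant under the translations in $E_{a_i}$. So up to $o(1)$, $E_{a_i}$ acts on the word by replacing $g$ with $E_{a_i}g$. This is $o(1)$ by (A3). Since $a\le a_i$, the image of the word under $E_a$ is also $o(1)$. In particular, this settles the case $k=1$.

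Suppose at least two letters have the top range, and choose two with no other top letter between them. The word then has the form $Z_0PYPZ_1$, where $P=\one_{(a_i,a_{i+1}]}(\hat u)$. Here $YP$ is an $s$-word as in Part~1, with fewer than $k$ $s$-letters. Since $\|YP\|\le C\|P\|\le C\sqrt{\beta_i}+o(1)$, the estimate \eqref{eq:pinch} gives
\[
 \|PYP\|\le C\beta_i+o(1).
\]
The operator $PZ_0^\dagger E_aX$ is a combination, with bounded total weight, of products of bounded functions. Each product begins with $P$ and contains an $s$-letter. So its norm is at most $C\sqrt{\beta_i}+o(1)$. Consequently
\[
 |\langle E_aX,Z_0PYPZ_1\rangle|\le C\beta_i^{3/2}+o(1).
\]

Adding the two kinds of terms,
\[
 \|X\|^2=\langle E_aX,Z-Z^{\le a}\rangle\le C\sum_i\beta_i^{3/2}+o(1)\le C\sqrt\delta+o(1).
\]
Here $C$ depends on $Z$ and $a$, but not on $\delta$. Let $\delta\to0$. The argument with $u$ and $s$ exchanged is identical, and completes the induction.
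\end{proof}

We also need to know that multiplying by $\Fc$ or $\Gc$ does not lead out of the class of words.

\begin{lemma}\label{lem:closure}
Let $Z$ be a $u$-word beginning with a $u$-letter. To any prescribed accuracy, up to $o(1)$, the operator $\Fc Z$ is a finite sum of $u$-words. Each is obtained by narrowing the range of the first letter of $Z$ and prefixing a centred $s$-letter. The same holds for $\Gc Z$ when $Z$ begins with an $s$-letter.
\end{lemma}

\begin{proof}
Write $Z=gf\cdots$, and split $g=\sum g_i$ into letters with ranges $(a_i,a_i+\delta]$. In $\Fc g_i$, split $\Fc$ at the depths $-a_i-2\delta$, $-a_i+\delta$ and $K$, where $K$ is large.

The lowest piece commutes with $g_i$ up to $o(1)$, by Lemma~\ref{lem:basic}(2). It then annihilates $f$, which is supported at depths above $-a_i$. Call the second piece $f_i$. The $g_i$ have disjoint supports, so by (A1)
\[
 \Big\|\sum f_ig_i\Big\|^2=\sum\|f_i\|^2\|g_i\|^2=O(\delta)+o(1).
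\]
The highest piece contributes $O(e^{-K/2})+o(1)$. The third piece gives the required words.
\end{proof}

\subsection{Evaluation of the moments}

The chosen block corresponds to the projection $P'=\one_{(0,\beta]}(\hat s)$.

\begin{theorem}\label{thm:block}
The average over $\eta$ of
\[
 \big|\,\|h(FGF)^{1/2}P'\|_\eta^2-c_h\,\beta\,\omega^+\omega^-\big|
\]
is at most $C\beta^{3/2}+o(1)$, with $C$ depending only on $h$. For every $\eta$ we also have $\|h(FGF)^{1/2}P'\|_\eta^2\le C\beta+o(1)$.
\end{theorem}

\begin{proof}
We first remove the noiseless channels. Put $\Omega=\one_{>-2\beta}(\hat u)P'$, so that
\[
 \|\Omega\|_\eta^2=\beta\omega^+\omega^-+O(\beta^2)+o(1).
\]
The remainder is $P'-\Omega=\one_{\le-2\beta}(\hat u)P'$. By Lemma~\ref{lem:basic}(2), the functions $\one_{\le-2\beta}$ and $G\one_{\le-2\beta}$ almost commute with $P'$ and $FP'$. Hence
\[
 GF(P'-\Omega)\approx FP'G\one_{\le-2\beta},
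\]
and the right side is annihilated by $1-F$. Since $h(FGF)\le FG(1-F)GF$, we conclude that, uniformly in $\eta$,
\[
 \|h(FGF)^{1/2}P'\|_\eta^2=\langle\Omega,h(FGF)\Omega\rangle_\eta+o(1).
\]
This proves the last assertion. By \eqref{eq:expand}, it remains to show that the average of $|\langle\Omega,Y\Omega\rangle_\eta|$ is $O(\beta^{3/2})+o(1)$ for each alternating product $Y$.

Lemma~\ref{lem:basic}(2) gives $\Fc\Omega\approx\one_{>-2\beta}(\hat u)\Fc P'$. If $Y=\Fc$, the claim follows from $\int\Fc P'=o(1)$, which is part of (A3). In all other cases,
\[
 Y\Omega\approx Y'\,\Gc\one_{>-2\beta}\,f,\qquad f\in\{P',\Fc P'\},
\]
where $Y'$ is either empty or an alternating product ending in $\Fc$.

Replace $\one_{>-2\beta}$ by $\one_{(\beta,K]}$. For large $K$ this costs $O(\beta)+o(1)$ in norm. After pairing with $\Omega$, the cost is $O(\beta^{3/2})+o(1)$.

Now $\Gc\one_{(\beta,K]}f$ is a $u$-word. By repeated use of Lemma~\ref{lem:closure}, its product with $Y'$ is approximated arbitrarily well by finite sums of $u$-words $Z$. Each of these contains a $u$-letter supported at depths above $\beta$. So $Z^{\le0}=0$, and Lemma~\ref{lem:smooth} gives $E_0Z\approx0$. On the other hand $E_0\Omega\approx\Omega$, by Lemma~\ref{lem:basic}(1). Therefore
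\[
 |\langle\Omega,Z\rangle_\eta|\le\|\Omega-E_0\Omega\|_\eta\|Z\|_\eta+\|\Omega\|_\eta\|E_0Z\|_\eta
\]
has average $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiply the estimate of Theorem~\ref{thm:block} by $\ell^{-2}\bar m^+\bar m^-$, average over $x$ and sum over the blocks. The averages over $N$ and over $\eta$ have comparable densities. Lemma~\ref{lem:blocks} then shows that the average over $N$ of
\[
 \Big|\frac N{\Ne}\langle\tr h(T)\rangle-c_h\Big|
\]
is at most $C\sqrt\beta+o(1)$. By Lemma~\ref{lem:restrict}, $\tr h(T(\theta))$ differs from its mean by $O(\mathcal E)=o(\Ne/N)$ in $L^1(d\theta)$. Let $\beta\to0$ and use \eqref{eq:ch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
The size of $\Ne$ is given by Lemma~\ref{lem:V}. Take $N_0=N$, $n=1$ and a fixed small $\beta$. The upper bound follows from the last assertion of Theorem~\ref{thm:block} and Lemma~\ref{lem:blocks}.

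For the lower bound, compute the squared norm of $(1-F)GF\,\one[\sigma^-\in I]$ in the $s$-representation. In the variables of any one block, it equals
\begin{equation}\label{eq:positive}
 \int\Psi(\eta\xi)\,d\nu_G(\xi),\qquad
 \Psi(w)=\int\one[\sigma^-\in I]\,F(s)(1-F(s+w))\,ds\ge0 .
\end{equation}
Consider a block in the middle half of $I$. We may assume $m^\pm\ge\ell N^{-c_1/2}$, since the other cases contribute negligibly to the sum of $m^+m^-/\ell^2$.

By (A1), (A3) and Lemma~\ref{lem:basic}(1), $(E_{-2}-E_{-3})G\approx\Gc\one_{(-3,-2]}$. The right side has norm bounded below, and is almost annihilated by $E_{-3}$. So $\nu_G$ has mass at least $c$ on the range
\begin{equation}\label{eq:range}
 \tfrac12e^{-3/\gamma}\le|\xi|\le e^{-2/\gamma}.
\end{equation}
In the same way, $\nu_F$ has mass at least $c$ on $\frac12\le|\lambda|\le e^{1/\gamma}$. For $\xi$ in \eqref{eq:range} and $w=\eta\xi$, it follows that
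\[
 \int F(s)(1-F(s+w))\,ds=2\int\sin^2(\lambda w/2)\,d\nu_F(\lambda)\ge ce^{-6/\gamma}.
\]
Inserting $\one[\sigma^-\in I]$ changes the left side by an amount that tends to zero as $N\to\infty$ at fixed $\eps$. For scales above $I$ this follows by iterating Lemma~\ref{lem:survive}(2). For scales below $I$ it follows from Lemma~\ref{lem:survive}(1) and (3).

Thus, in the normalization $\tr_x$, the range \eqref{eq:range} contributes at least $c_\eps m^+m^-/\ell^2$ to \eqref{eq:positive}. In the original variables, the ranges belonging to different blocks have bounded overlap. We sum them and apply \eqref{eq:quantum}, together with \eqref{eq:class} for the middle half of $I$. Since $\mathcal E\,N/\Ne\to0$ at fixed $\eps$, the lower bound follows.
\end{proof}

\begin{remark}
The conductance is carried by the short trajectories. By the proof of Lemma~\ref{lem:commute}, $\tr\bt_k^\dagger\bt_k$ tends to the area of the set of points of $L_1$ that first return at time $k$ and do so in $L_2$. By the proof of Lemma~\ref{lem:gates}, these areas add up to $(p_1p_2+o(1))\eps$. This gives the Fano factor stated in the introduction.
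\end{remark}

\section{Conclusions}

For every smooth area-preserving Anosov map of the torus with small leads, the transmission eigenvalues divide into two groups. Trajectories whose total expansion is well below $1/\hbar$ give commuting projections, and hence noiseless channels. The other trajectories give free projections, and hence the random matrix law. The count \eqref{eq:Neff} of the second group is classical. This establishes effective RMT for the density of transmission eigenvalues, without an ensemble and without diagrammatic rules.

The smallness of the leads serves two purposes. It makes the semiclassical errors smaller than the weight of the long trajectories. It also spreads the escape over many scales, and this is what produces freeness in Lemma~\ref{lem:smooth}. The variation of $\hbar$ is used only once, to prove \eqref{eq:pinch}. We expect that fluctuations of the expansion rate can replace it for genuinely nonlinear maps, so that Theorem~\ref{thm:main} holds for all $N$, but we have not proved this.

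Our errors are small relative to $\Ne$, but are far larger than one. Weak localization and conductance fluctuations therefore remain open, and effective RMT is not expected to describe the former \cite{BR}. A second open problem is the extension to billiards with waveguides. Section~\ref{sec:sum} uses only (A1)--(A4), so the missing ingredients are the billiard versions of Sections~\ref{sec:classical} to \ref{sec:restrict}.

\end{document}
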